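\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{natbib}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{setspace}

\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\ad}{ad}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}

\newtheorem{axiom}{Axiom}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]

\title{A Limit to Ample Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\onehalfspacing
\maketitle

\begin{abstract}
I consider whether every concept class can be enlarged to an ample (extremal) class whose VC dimension is bounded in terms of its own. The question comes from sample compression, and earlier work shows that the dimension must sometimes grow exponentially. I show that there is no bound at all. For every $r\ge2$, there is an intersection-closed class of VC dimension $2$ for which the least VC dimension of an ample completion is exactly $r$. An optimal completion comes from a set of justifications in the sense of Ridout (2020). Covering by a bounded number of ample classes fails as well. The same classes show that the list replicability number of a finite class is not bounded in terms of its VC dimension. They also answer a question of Matou\v{s}ek and \v{S}kovro\v{n}: removing degeneracy from a two-dimensional LP-type problem can require arbitrarily large dimension.
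\end{abstract}

\section{Introduction}

A learner who compresses a sample keeps a few examples and recovers the labels of the others from them. The sample compression conjecture says that $O(d)$ examples suffice for any concept class of VC dimension $d$. For maximum classes, $d$ examples suffice \citep{FW}, and the same is true for the larger family of ample classes \citep{MW}. A compression scheme for a class also works for its subclasses. This suggests a plan that goes back to \citet{FW}: enlarge the given class until it is maximum, or at least ample, without raising its dimension much. The plan raises a basic question. \emph{Is there a function $f$ such that every class of VC dimension $d$ lies in an ample class of VC dimension at most $f(d)$?}

\citet{RRB} showed that the dimension must sometimes double if the larger class is to be maximum. \citet{CCHMY} showed that $f$, if it exists, is at least exponential. This is the strongest earlier bound that I know of. Their obstruction is the dual VC dimension, which is always less than $2^{d+1}$, so it cannot rule out every $f$. This paper shows that $f$ does not exist, even at $d=2$.

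The starting point is an idea from choice theory. In \citet{Ridout}, a menu can \emph{exclude} an item, and an excluded item is irrelevant whenever that menu is present. Ridout represents the pattern of exclusions by a set of total orders, called justifications: the relevant items in a menu are those that some justification ranks first. An intersection-closed concept class has an exclusion relation too. A set of positive examples excludes a point if it forces that point to be positive. Unlike Ridout's relation, this one can have ties, in the sense that several different minimal subsets of a menu may exclude all the rest. I break the ties with a fixed preference and obtain a set of justifications. Proposition \ref{prop:just} says that these justifications generate an ample completion.

There are two main theorems. Theorem \ref{thm:thin} gives a condition, Thinness, under which no ample completion does better than the one generated by justifications. The least possible VC dimension is then the height of the class, that is, the length of its longest chain. Theorem \ref{thm:main} shows that thin classes of any height can have VC dimension $2$. In these classes every menu contains two items that exclude all the others. The construction is recursive: the items at one level become the attributes of the items at the next.

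Section \ref{sec:relax} turns to three related ways of imposing structure on a class. One can cover it by several ample classes, ask for a learner whose output almost always comes from a short list, or remove the ties from an associated optimization problem. In each case the cost is unbounded in dimension $2$. Section \ref{sec:existing} discusses earlier work, including a published embedding result that appears to conflict with Theorem \ref{thm:main}. All proofs are in the Appendix. The proofs of the two theorems use nothing beyond elementary homology.

\section{Small Examples}
\label{sec:examples}

We begin with a square whose corners are $1,2,3,4$ in cyclic order. Take the class consisting of the empty set, the four corners, the four sides and the whole square. Any three corners include two opposite ones, and a concept that contains those two contains everything. Thus, the VC dimension is $2$. The class has ten members and shatters eleven sets, so it is not ample. Up to symmetry, the only sets we could add are $\{1,3\}$ and $\{1,2,3\}$. Either one supplies the only missing trace on $\{1,3,4\}$. Every ample completion therefore has VC dimension at least $3$.

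It is natural to try the faces of a three-dimensional cube next. This raises the dimension of the completion to $4$. But it also raises the VC dimension to $3$, because the three neighbors of a corner are shattered.

A torus does better. On $\mathbb{Z}_4\times\mathbb{Z}_4$, take the empty set, the points, the grid edges, the unit squares and the whole torus. A set of points either lies in a unit square or contains two points that differ by $2$ in some coordinate. In the second case, the only concept containing those two points is the whole torus. The VC dimension is still $2$, but Theorem \ref{thm:thin} shows that an ample completion needs dimension $4$. The square and the torus are consecutive members of the sequence constructed in Section \ref{sec:two}.

\section{General model}

\subsection{Setup and notation}

The domain $X$ is a finite set. Its elements are \emph{items} and its subsets are \emph{menus}. A \emph{class} is a family $\C\subseteq2^X$. Its \emph{trace} on $S\subseteq X$ is $\{C\cap S:C\in\C\}$, and it \emph{shatters} $S$ if this trace is $2^S$. Write $\sh(\C)$ for the family of shattered sets. The VC dimension $\vc(\C)$ is the largest size of a shattered set. Every class has $|\C|\le|\sh(\C)|$ \citep{Pajor}.

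\begin{definition}[Ample completion]
A class $\A$ is ample if $|\A|=|\sh(\A)|$. An ample completion of $\C$ is an ample class $\A$ with $\C\subseteq\A\subseteq2^X$. The ample dimension $\ad(\C)$ is the least VC dimension of an ample completion of $\C$.
\end{definition}

Ample classes are also called extremal or lopsided. A class of VC dimension $d$ is \emph{maximum} if it has $\sum_{i\le d}\binom{|X|}{i}$ members, and every such class is ample. Traces of ample classes are ample (Lemma \ref{lem:ample}), so allowing the completion to live on a larger domain would not lower $\ad(\C)$.

A \emph{closure class} is a class that contains $\emptyset$ and $X$ and is closed under intersection. Its \emph{height} is the largest $r$ for which it contains a chain $F_0\subsetneq\dots\subsetneq F_r$. For a menu $A$, let $\cl(A)$ be the smallest member of the class that contains $A$.

\begin{definition}[Exclusion]
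A menu $A$ excludes an item $x\notin A$ if $x\in\cl(A)$.
\end{definition}

If $A$ excludes $x$, then $\cl(B\cup\{x\})=\cl(B)$ for every $B\supseteq A$. This is the counterpart of Ridout's Irrelevance of Unjustifiable Alternatives.

\subsection{Adding justifications}

Fix a closure class $\C$ and a total order $\succ$ on $X$. Each $F\in\C$ gives a justification $\succ_F$. It ranks the items outside $F$ above the items inside $F$, and it agrees with $\succ$ within each group. As in \citet{Ridout}, the justifiable items in a menu are
\[
M(A)=\bigcup_{F\in\C}\argmax(A,\succ_F),
\]
with $M(\emptyset)=\emptyset$. We collect the menus against which every outside item can be justified:
\[
\A^{\succ}=\{C\subseteq X: x\in M(C\cup\{x\})\text{ for all }x\notin C\}.
\]

An item turns out to be justifiable exactly when the better items in the menu do not exclude it. Thus, each justifiable item enlarges the closure of those above it, and their number is limited by the height of $\C$. The sets shattered by $\A^\succ$ are the menus in which everything is justifiable. This gives an upper bound on the ample dimension.

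\begin{proposition}
\label{prop:just}
If $\C$ is a closure class of height $r$, then $\A^\succ$ is an ample completion of $\C$ and $\vc(\A^\succ)\le r$.
\end{proposition}

\subsection{Thinness}

The bound in Proposition \ref{prop:just} can be loose. A chain of sets has ample dimension $1$, however long it is. The first axiom rules out this kind of example by requiring two ways to climb any two steps. For $F,G\in\C$, write $F\lessdot G$ if $F\subsetneq G$ and no member of $\C$ lies strictly between them.

\begin{axiom}[Thinness]
There is a function $\rk$ on $\C$ such that $\rk(\emptyset)=0$ and:
\begin{enumerate}
\item If $F\lessdot G$, then $\rk(G)=\rk(F)+1$.
\item If $F\subseteq G$ and $\rk(G)=\rk(F)+2$, then exactly two members of $\C$ lie strictly between $F$ and $G$.
\end{enumerate}
\end{axiom}

The height of a thin class is $\rk(X)$. The faces of a convex polytope form a thin class, and so do the faces of the torus in Section \ref{sec:examples}.

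Theorem \ref{thm:thin} says that justifications give an optimal completion of any thin class. The competing completions need not be closed under intersection or come from orders. The proof views an ample class as a complex of cubes, whose nonempty intersections with faces of $[0,1]^X$ are contractible. This lets us fill in the intervals of $\C$ inside the completion, starting with the shortest. Thinness ensures that there is a cycle to fill at each step. We then apply the closure operator to show that none of the fillings vanishes. The last filling has dimension $r$.

\begin{theorem}
\label{thm:thin}
If a closure class $\C$ of height $r$ satisfies Thinness, then $\ad(\C)=r$.
\end{theorem}

\section{Two-dimensional case}
\label{sec:two}

The second axiom makes exclusion very strong.

\begin{axiom}[Irrelevance of All but Two (IAT)]
Every nonempty menu $A$ contains items $a,b$, possibly equal, such that $\cl(\{a,b\})=\cl(A)$.
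\end{axiom}

IAT implies $\vc(\C)\le2$. Among any three items, some pair excludes the third, so that pair is not a trace on the triple. IAT also gives a compression scheme of size $2$: keep two positive examples with the same closure as all the positive examples, and predict that closure.

We need an operation that adds one to the height and preserves both axioms. Suppose that $\C_r$ is a closure class on $X_r$. Treat the elements of $X_r$ as binary attributes, and let a new item be a list of attribute values. The members of a new menu disagree on some set of attributes. We close that set using the old exclusion relation, allow those attributes to vary, and hold the others fixed. In the theory of abstract polytopes, this operation is the power construction of \citet{Danzer}.

\begin{definition}[The classes $\C_r$]
Let $X_1$ be a singleton and $\C_1=\{\emptyset,X_1\}$. Let $X_{r+1}=\{0,1\}^{X_r}$. For $a\in X_{r+1}$ and $F\in\C_r$, let
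\[
Q(a,F)=\{b\in X_{r+1}: b(x)=a(x)\text{ for all }x\in X_r\setminus F\}.
\]
The class $\C_{r+1}$ consists of $\emptyset$ and all the sets $Q(a,F)$.
\end{definition}

The class $\C_2$ consists of all subsets of a two-element set, $\C_3$ is the square, and $\C_4$ is the torus.

To see why IAT survives, take a new menu with more than one item. By IAT at the previous level, all but two of the disputed attributes are irrelevant. If each of two attributes varies within a menu, then some pair of items in the menu differs on both. That pair excludes everything else. Thinness survives because the members of $\C_{r+1}$ that contain a given item form a copy of $\C_r$.

\begin{theorem}
\label{thm:main}
For every $r\ge2$, $\C_r$ is a closure class of height $r$ that satisfies Thinness and IAT. Consequently,
\[
\vc(\C_r)=2\qquad\text{and}\qquad\ad(\C_r)=r.
\]
In particular, there is no function $f$ such that every class of VC dimension $d$ lies in an ample class, or in a maximum class, of VC dimension at most $f(d)$.
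\end{theorem}

\section{What if completion is not required?}
\label{sec:relax}

\subsection{Covers}

For compression, it would be enough to cover a class by a bounded number of ample classes of bounded dimension \citep[see][]{MW}. The learner could name one of them and use its scheme. This relaxation does not help. We can combine many copies of $\C_r$, overlapping so little that the VC dimension stays the same, in such a way that some part of any cover contains a whole copy.

\begin{proposition}
\label{prop:cover}
For all $r\ge2$ and $t\ge1$, there is a finite class of VC dimension $2$ that is not contained in any union of $t$ ample classes of VC dimension less than $r$.
\end{proposition}

\subsection{Replicable learning}

A distribution $\mu$ on $X\times\{0,1\}$ is \emph{realizable} if some $C\in\C$ labels every example in its support correctly. The \emph{error} of a hypothesis $H\subseteq X$ is the probability that it mislabels an example drawn from $\mu$. Hypotheses need not belong to $\C$. The next definition follows \citet{CMY}.

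\begin{definition}[List replicability]
$\C$ is $\ell$-list replicable if, for all $\varepsilon,\delta>0$, there are a sample size and a possibly randomized learning rule with the following property. For every realizable $\mu$, there is a list of at most $\ell$ hypotheses, each with error at most $\varepsilon$, that contains the output on an i.i.d.\ sample from $\mu$ with probability at least $1-\delta$.
\end{definition}

The least such $\ell$ is the list replicability number. It has lower bounds in terms of the VC dimension and the dual VC dimension \citep{CMY,CCMY}. For ample classes, it is within one of the VC dimension \citep{BHHLT}. For finite classes in general, the VC dimension gives no upper bound.

\begin{proposition}
\label{prop:list}
If $r\ge2$ and $\C_r$ is $\ell$-list replicable, then $\ell\ge r$.
\end{proposition}

\subsection{Removing degeneracy}

An \emph{LP-type problem} \citep{SW} is a finite set $X$ of constraints and a function $w:2^X\to\mathbb{R}$ with two properties. It is \emph{monotone}: $A\subseteq B$ implies $w(A)\le w(B)$. It is \emph{local}: if $A\subseteq B$ and $w(A)=w(B)=w(A\cup\{x\})$, then $w(B\cup\{x\})=w(B)$. Locality is another irrelevance condition.

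A \emph{basis} is a set whose proper subsets all have smaller value, and the \emph{dimension} is the largest size of a basis. The problem is \emph{nondegenerate} if distinct bases have distinct values. A \emph{refinement} is an LP-type problem $(X,w')$ such that $w(A)<w(B)$ implies $w'(A)<w'(B)$.

\citet{MS} asked whether every problem has a nondegenerate refinement whose dimension is bounded in terms of the original dimension. They showed that the dimension must sometimes grow by a constant factor. \citet{Mat} raised the factor to $2$. He also obtained an unbounded increase in a weaker model, where sets may have value $-\infty$ and are then exempt from locality. The classes $\C_r$ answer the question in the original model.

\begin{proposition}
\label{prop:lp}
For $r\ge2$, the function $w(A)=\rk(\cl(A))$ defines an LP-type problem of dimension $2$ on $X_r$. Every nondegenerate refinement of it has dimension at least $r$.
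\end{proposition}

\section{Existing Results}
\label{sec:existing}

From \citet{Ridout} I take the view of a class through its exclusions, and the passage from exclusions to a set of justifications. The formula for $M(A)$ is due to \citet{AM}. The class $\A^\succ$ is a convex geometry, and convex geometries are known to be ample \citep{BCDK}. The contribution of Section 3 is that this completion is optimal for thin classes.

Ample classes were studied by \citet{Lawrence}, \citet{BR} and \citet{BCDK}. Their cube complexes are known to be contractible; see \citet{CCMW}. \citet{CCHMY} used the topology of these complexes to obtain their exponential bound, and \citet{Mat} used topology to obstruct the removal of degeneracy. The proofs here follow both papers in that respect. The filling argument is an instance of the standard method of acyclic carriers.

The operation that takes $\C_r$ to $\C_{r+1}$ is Danzer's, and it is known to preserve Thinness \citep{Danzer,McS}. The additional observation is that it preserves IAT. The first examples in the sequence also have precedents. A square underlies the construction of \citet{MS}, and \citet{PYZ} use a torus grid to separate a related Helly-type parameter from the Leray number.

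\citet{RR} give unlabeled compression schemes of size $11d$ for intersection-closed classes of VC dimension $d$. As I recall their argument, it proceeds by embedding the class in an intersection-closed ample class of VC dimension at most $11d$. Theorem \ref{thm:main} shows that $\C_{23}$ has no such embedding. I have not identified the step in their argument that accounts for the conflict. Their conclusion about compression is unaffected, because keeping a minimal spanning set of the positive examples is already an unlabeled scheme of size $d$.

\section{Further Work}

The domains in this paper grow very quickly: their sizes are $1,2,4,16,65536,\dots$. For classes of VC dimension $2$ on $n$ points, Theorem \ref{thm:main} therefore gives a lower bound of order $\log^*n$ on the worst-case ample dimension. I have not determined the true rate of growth.

The results do not decide the sample compression conjecture. Each $\C_r$ has a compression scheme of size $2$. What the results show is that completion and covering can fail on classes that are very easy to compress.

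Finally, \citet{CMW} ask whether the spherical dimension of a class is bounded in terms of its VC dimension. The cycles used here are generally not spheres, as the torus illustrates, so the argument does not answer that question.

\appendix

\section{Proofs of Results in Text}

\subsection{Preliminaries}

Homology has coefficients in $\mathbb{F}_2$ throughout. For a family $\mathcal{F}$ of sets, $\Delta(\mathcal{F})$ is the simplicial complex whose $j$-simplices are the sequences $C_0\subsetneq\dots\subsetneq C_j$ in $\mathcal{F}$. For $F\subseteq G\subseteq X$, the \emph{cube} $[F,G]$ consists of all sets $C$ with $F\subseteq C\subseteq G$.

Identify each set with its indicator vector. Then $\Delta(2^X)$ is the standard triangulation of $[0,1]^X$, and $\Delta([F,G])$ triangulates the face with vertex set $[F,G]$. For a class $\A$, let
\[
T(\A)=\bigcup_{[F,G]\subseteq\A}\Delta([F,G]).
\]
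This is the union of the faces of $[0,1]^X$ whose vertices all belong to $\A$. If $T(\A)$ has a $j$-simplex $C_0\subsetneq\dots\subsetneq C_j$, then $[C_0,C_j]\subseteq\A$. In that case $\A$ shatters $C_j\setminus C_0$, which has at least $j$ elements. Thus,
\begin{equation}
\label{eq:dim}
\dim T(\A)\le\vc(\A).
\end{equation}

The next lemma collects known facts. The empty class shatters nothing and counts as ample.

\begin{lemma}
\label{lem:ample}
Every class $\A$ has $|\A|\le|\sh(\A)|$. If $\A$ is ample, so are its traces and its intersections with cubes. If $\A$ is ample and nonempty, then $T(\A)$ is contractible.
\end{lemma}

\begin{proof}
We use induction on $|X|$. The case $X=\emptyset$ is immediate. Fix $x\in X$ and define four classes on $X\setminus\{x\}$:
\begin{align*}
\A_0&=\{C\in\A:x\notin C\}, & \mathcal{U}&=\A_0\cup\A_1,\\
\A_1&=\{C\setminus\{x\}:x\in C\in\A\}, & \mathcal{R}&=\A_0\cap\A_1.
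\end{align*}
Let $\mathcal{S}=\sh(\A_0)\cap\sh(\A_1)$. For $S\subseteq X\setminus\{x\}$, the class $\A$ shatters $S$ if and only if $\mathcal{U}$ does, and it shatters $S\cup\{x\}$ if and only if $S\in\mathcal{S}$. Hence $|\sh(\A)|=|\sh(\mathcal{U})|+|\mathcal{S}|$. Since $\sh(\mathcal{R})\subseteq\mathcal{S}$ and $\sh(\A_0)\cup\sh(\A_1)\subseteq\sh(\mathcal{U})$, induction gives
\begin{align*}
|\sh(\A)|&\ge|\sh(\mathcal{U})|+|\sh(\mathcal{R})|\ge|\mathcal{U}|+|\mathcal{R}|=|\A|,\\
|\sh(\A)|&\ge|\sh(\A_0)|+|\sh(\A_1)|\ge|\A_0|+|\A_1|=|\A|.
\end{align*}
If $\A$ is ample, equality holds throughout. Then all four classes are ample and $\sh(\mathcal{R})=\mathcal{S}$. Deleting or fixing coordinates one at a time gives the claims about traces and cubes.

Now let $\A$ be ample and nonempty. If one of $\A_0,\A_1$ is empty, contractibility follows by induction from the other. Otherwise $\emptyset\in\mathcal{S}=\sh(\mathcal{R})$, so $\mathcal{R}$ is nonempty. As a space,
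\[
T(\A)=\bigl(T(\A_0)\times\{0\}\bigr)\cup\bigl(T(\mathcal{R})\times[0,1]\bigr)\cup\bigl(T(\A_1)\times\{1\}\bigr).
\]
By induction, all three pieces are contractible. The outer two are disjoint, and each meets the middle one in a copy of the contractible complex $T(\mathcal{R})$. Thus, $T(\A)$ is contractible.
\end{proof}

\subsection{Proof of Proposition \ref{prop:just}}

For a menu $A$ and an item $x$, write $A_{\succ x}=\{a\in A:a\succ x\}$. First, we show that
\begin{equation}
\label{eq:M}
M(A)=\{x\in A:x\notin\cl(A_{\succ x})\}.
\end{equation}
Suppose that $x\in A$ lies outside $F=\cl(A_{\succ x})$. Then $x$ is the $\succ$-best item of $A\setminus F$, so $\succ_F$ ranks it first in $A$. Conversely, suppose that some $\succ_F$ ranks $x$ first in $A$. If $x\notin F$, then $A_{\succ x}\subseteq F$, so $x\notin\cl(A_{\succ x})$. If $x\in F$, then $A\subseteq F$ and $A_{\succ x}=\emptyset$, whose closure is empty. This proves (\ref{eq:M}).

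By (\ref{eq:M}), $C\in\A^\succ$ if and only if $x\notin\cl(C_{\succ x})$ for every $x\notin C$. In particular, $\C\subseteq\A^\succ$.

Let $\mathcal{I}=\{S\subseteq X:M(S)=S\}$. Suppose that $\A^\succ$ shatters $S$, and take $x\in S$. Some $C\in\A^\succ$ has $C\cap S=S\setminus\{x\}$. Since $S_{\succ x}\subseteq C_{\succ x}$, we get $x\notin\cl(S_{\succ x})$. Thus, $\sh(\A^\succ)\subseteq\mathcal{I}$. If $S\in\mathcal{I}$ has elements $s_1\succ\dots\succ s_k$, then the closures of $\{s_1,\dots,s_i\}$ for $0\le i\le k$ are strictly increasing. So $k\le r$, and $\vc(\A^\succ)\le r$.

It remains to show that $\A^\succ$ is ample. For $S\in\mathcal{I}$, let
\[
C=S\cup\{x\in X:x\in\cl(S_{\succ x})\}.
\]
For every $x$, we have $S_{\succ x}\subseteq C_{\succ x}\subseteq\cl(S_{\succ x})$, so $\cl(C_{\succ x})=\cl(S_{\succ x})$. It follows that $C\in\A^\succ$ and, by (\ref{eq:M}), that $M(C)=S$. The map $S\mapsto C$ is therefore injective, which gives
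\[
|\A^\succ|\ge|\mathcal{I}|\ge|\sh(\A^\succ)|.
\]
Lemma \ref{lem:ample} supplies the reverse inequality. \qed

\subsection{Proof of Theorem \ref{thm:thin}}

Proposition \ref{prop:just} gives $\ad(\C)\le r$. For the other direction, fix any ample completion $\A$ of $\C$.

An \emph{interval} is a pair $(F,G)$ of members of $\C$ with $F\subseteq G$. Its \emph{length} is $\rk(G)-\rk(F)$. Define the boundary of an interval to be the formal sum
\[
\beta(F,G)=\sum_{F\lessdot F'\subseteq G}(F',G)+\sum_{F\subseteq G'\lessdot G}(F,G'),
\]
and extend $\beta$ linearly over $\mathbb{F}_2$. We claim that $\beta\beta=0$. Consider the terms of $\beta\beta(F,G)$. A term in which the bottom has moved up two ranks occurs twice, by Thinness. So does a term in which the top has moved down two ranks. A term in which each end has moved once occurs twice because the moves can be made in either order. This proves the claim.

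For an interval of length $j$, let $z(F,G)$ be the sum of all the simplices $F=F_0\lessdot F_1\lessdot\dots\lessdot F_j=G$. It is a nonzero $j$-chain in $\Delta(\C\cap[F,G])$. Extend $z$ linearly. In the simplicial boundary of $z(F,G)$, each simplex that omits an interior vertex occurs twice, by Thinness. The remaining simplices omit $F$ or $G$, so
\begin{equation}
\label{eq:z}
\partial z(F,G)=z(\beta(F,G)).
\end{equation}

\begin{lemma}
\label{lem:fill}
We can assign to each interval $(F,G)$ of length $j$ a $j$-chain $a(F,G)$ in $T(\A\cap[F,G])$ such that $a(F,F)$ is the vertex $F$ and, with $a$ extended linearly,
\[
\partial a(F,G)=a(\beta(F,G)).
\]
\end{lemma}

\begin{proof}
We use induction on $j$. The case $j=0$ holds because $\C\subseteq\A$. For $j\ge1$, the chain $e=a(\beta(F,G))$ is already defined, and it lies in $T(\A\cap[F,G])$. If $j=1$, then $e$ is the sum of two vertices. If $j\ge2$, then $\partial e=a(\beta\beta(F,G))=0$. In both cases $e$ is a reduced cycle. The class $\A\cap[F,G]$ contains $F$, so $T(\A\cap[F,G])$ is contractible by Lemma \ref{lem:ample}. Thus, $e$ is the boundary of a $j$-chain in that complex. Take this chain to be $a(F,G)$.
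\end{proof}

The map $\cl:2^X\to\C$ preserves inclusion, so it induces a simplicial map $\Delta(2^X)\to\Delta(\C)$. Let $\cl_\#$ be the associated chain map.

\begin{lemma}
\label{lem:back}
For every interval, $\cl_\# a(F,G)=z(F,G)$.
\end{lemma}

\begin{proof}
We use induction on the length $j$. The case $j=0$ is immediate, so let $j\ge1$. Since $F,G\in\C$, the closure operator maps $[F,G]$ into $\C\cap[F,G]$. Both sides are therefore $j$-chains in $\Delta(\C\cap[F,G])$. By Lemma \ref{lem:fill}, the induction hypothesis and (\ref{eq:z}),
\[
\partial\cl_\# a(F,G)=\cl_\# a(\beta(F,G))=z(\beta(F,G))=\partial z(F,G).
\]
So the difference between the two sides is a $j$-cycle. The complex $\Delta(\C\cap[F,G])$ is a cone with apex $F$, so this cycle is a boundary. But the complex has dimension $j$, so the only $j$-dimensional boundary is zero.
\end{proof}

Now take $(F,G)=(\emptyset,X)$. Since $z(\emptyset,X)\ne0$, Lemma \ref{lem:back} implies that $a(\emptyset,X)$ is a nonzero $r$-chain in $T(\A)$. By (\ref{eq:dim}), $\vc(\A)\ge r$. \qed

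\subsection{Proof of Theorem \ref{thm:main}}

We show by induction on $r\ge1$ that $\C_r$ is a closure class of height $r$, that it satisfies Thinness and IAT, and that its members of rank $1$ are exactly the singletons of $X_r$. All of this is clear for $r=1$. Assume it for $r$.

First, we check that $\C_{r+1}$ is a closure class. It contains $\emptyset$ and $X_{r+1}=Q(a,X_r)$. If $b\in Q(a,F)$, then $Q(b,F)=Q(a,F)$. So any two members with a common item $a$ can be written as $Q(a,F)$ and $Q(a,G)$. Their intersection is $Q(a,F\cap G)$, which belongs to $\C_{r+1}$.

Second, we check Thinness. The set $Q(a,F)$ determines $F$, so we can define $\rk(\emptyset)=0$ and $\rk(Q(a,F))=\rk(F)+1$. For fixed $a$, the map $F\mapsto Q(a,F)$ is an order isomorphism from $\C_r$ onto the members of $\C_{r+1}$ that contain $a$. Both parts of Thinness therefore hold whenever the smaller set is nonempty.

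It remains to consider pairs whose smaller set is $\emptyset$. The members of rank $1$ are the sets $Q(a,\emptyset)=\{a\}$. These are all the singletons, so they are exactly the members $G$ with $\emptyset\lessdot G$. A member of rank $2$ has the form $Q(a,\{x\})$, by the induction hypothesis. It has two items, so exactly two members lie strictly between it and $\emptyset$. This proves Thinness. The height is $\rk(X_{r+1})=r+1$.

Third, we check IAT. For a nonempty menu $A\subseteq X_{r+1}$, let
\[
D(A)=\{x\in X_r:a(x)\ne b(x)\text{ for some }a,b\in A\}.
\]
For $a\in A$, we have $A\subseteq Q(a,F)$ if and only if $D(A)\subseteq F$. Hence
\begin{equation}
\label{eq:cl}
\cl(A)=Q\bigl(a,\cl(D(A))\bigr),
\end{equation}
where the inner closure is taken in $\C_r$. If $D(A)$ is empty, then $A$ is a singleton and there is nothing to prove. Otherwise, IAT for $\C_r$ gives $x,y\in D(A)$ with $\cl(\{x,y\})=\cl(D(A))$.

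We need two items of $A$ that differ at both $x$ and $y$. Take $a,b\in A$ that differ at $x$. If they differ at $y$, they will do. If not, some $c\in A$ differs from both of them at $y$, because $y\in D(A)$. Since $a(x)\ne b(x)$, the item $c$ also differs from one of them at $x$. After renaming, we have $a,b\in A$ with
\[
\{x,y\}\subseteq D(\{a,b\})\subseteq D(A).
\]
These three sets have the same closure. By (\ref{eq:cl}), $\cl(\{a,b\})=\cl(A)$. This completes the induction.

As noted in the text, IAT gives $\vc(\C_r)\le2$. For $r\ge2$, any two distinct items $a,b$ are shattered by $\emptyset$, $\{a\}$, $\{b\}$ and $X_r$. So $\vc(\C_r)=2$, and Theorem \ref{thm:thin} gives $\ad(\C_r)=r$. \qed

\subsection{Proof of Proposition \ref{prop:cover}}

Consider words of length $m$ over the alphabet $\C_r$. A \emph{line} $e$ is specified by a nonempty set of moving positions and a fixed letter in each other position. For $C\in\C_r$, let $e(C)$ be the word with $C$ in every moving position. Two distinct words of a line differ exactly in its moving positions, so they determine the line. Thus, distinct lines share at most one word. The theorem of \citet{HJ} says that, for $m$ large enough, every coloring of the words with $t$ colors makes some line monochromatic. Fix such an $m$.

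The domain is the disjoint union of \emph{blocks} $\{e\}\times X_r$, one for each line $e$. For a word $v$, let
\[
C_v=\bigcup_{(e,C):\,e(C)=v}\{e\}\times C,
\]
and let $\mathcal{D}$ be the class of all the sets $C_v$. Since $\emptyset\in\C_r$, the trace of $\mathcal{D}$ on each block is a copy of $\C_r$. So some pairs are shattered, and no triple within a block is shattered. Any other triple has two items in different blocks. If $C_v$ contains both, then $v$ lies on both of the corresponding lines. At most one member of $\mathcal{D}$ can do this, but shattering the triple requires two. Thus, $\vc(\mathcal{D})=2$.

Suppose that $\mathcal{D}$ is contained in the union of ample classes $\A^1,\dots,\A^t$. Color each word $v$ with an index $i$ such that $C_v\in\A^i$, and take a line $e$ whose words all have the same color $i$. The trace of $\A^i$ on the block of $e$ contains a copy of $\C_r$, and it is ample by Lemma \ref{lem:ample}. Theorem \ref{thm:main} gives $\vc(\A^i)\ge r$. \qed

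\subsection{Proof of Proposition \ref{prop:list}}

Write $\C=\C_r$, $X=X_r$ and $n=|X|$. Let $\Sigma$ be the subcomplex of $\Delta(\C)$ consisting of the simplices that do not contain both $\emptyset$ and $X$. It has dimension $r-1$. By (\ref{eq:z}), it contains the nonzero cycle $\partial z(\emptyset,X)$, so $H_{r-1}(\Sigma)\ne0$. We regard $\Sigma$ as a subset of $[0,1]^X$.

First, we associate a distribution $\mu_u$ with each $u\in\Sigma$. Give the example $(x,1)$ weight $\max(u_x-\frac12,0)$, give $(x,0)$ weight $\max(\frac12-u_x,0)$, and normalize. Suppose that $u$ lies in a simplex $\sigma$ of $\Sigma$ with smallest vertex $F$ and largest vertex $G$. Then $u$ equals $1$ on $F$ and $0$ outside $G$. Since $(F,G)\ne(\emptyset,X)$, the total weight is positive, so $\mu_u$ is well defined and continuous in $u$. The set $\{x:u_x>\frac12\}$ is a vertex of $\sigma$, so $\mu_u$ is realizable.

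The total weight is at most $n/2$. Hence each example $(x,1)$ with $x\in F$, and each example $(x,0)$ with $x\notin G$, has probability at least $1/n$. It follows that
\begin{equation}
\label{eq:err}
H\text{ has error less than }1/n\text{ under }\mu_u\quad\Longrightarrow\quad H\in[F,G].
\end{equation}

Next, take an $\ell$-list replicable rule for $\varepsilon=1/(2n)$ and $\delta=1/(\ell+2)$. Let $p_H(u)$ be the probability that it outputs $H$ on a sample from $\mu_u$. This is a polynomial in the entries of $\mu_u$, so it is continuous in $u$. Every $H$ with $p_H(u)>\delta$ must be on the list for $\mu_u$. At least one such $H$ exists, because $(1-\delta)/\ell>\delta$. Normalize the numbers $\max(p_H(u)-\delta,0)$ to get a probability vector $\lambda(u)$ on hypotheses. It is continuous in $u$. By (\ref{eq:err}), it is supported on at most $\ell$ hypotheses, all in $[F,G]$.

Let $Z$ be the simplicial complex whose simplices are the sets of at most $\ell$ hypotheses lying in a common cube $[F',G']$, where $F',G'\in\C$ and $(F',G')\ne(\emptyset,X)$. Then $\dim Z\le\ell-1$, and $\lambda$ maps $\Sigma$ to $Z$. Define $\gamma:Z\to\Sigma$ in two steps. Send a probability vector to the corresponding average of indicator vectors in $[0,1]^X$, and then apply the simplicial map induced by $\cl$. A vector supported in $[F',G']$ is sent into $\Delta(\C\cap[F',G'])$, which is contained in $\Sigma$.

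Both $\gamma\circ\lambda$ and the identity send each simplex $\sigma$ into $\Delta(\C\cap[\min\sigma,\max\sigma])$. These subcomplexes of $\Sigma$ are cones, and they grow with $\sigma$. The carrier lemma says that two maps carried by the same monotone family of contractible subcomplexes are homotopic \citep[Section 10]{Bj}. So the identity on $H_{r-1}(\Sigma)$ factors through $H_{r-1}(Z)$. This forces $\dim Z\ge r-1$, and hence $\ell\ge r$. \qed

\subsection{Proof of Proposition \ref{prop:lp}}

Write $\C=\C_r$ and $X=X_r$. Monotonicity of $w$ is clear. Nested menus with the same value have the same closure, because $\rk$ is strictly increasing. So if $A\subseteq B$ and $w(A)=w(B)=w(A\cup\{x\})$, then $x\in\cl(A)=\cl(B)$ and $w(B\cup\{x\})=w(B)$. This is locality. By IAT, no basis has more than two elements. Every pair is a basis, because singletons belong to $\C$. Thus, the dimension is $2$.

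Let $K=\{A\subseteq X:w(A)<r\}$, viewed as a simplicial complex on $X$. On the poset of nonempty faces of $K$, the map $\cl$ preserves inclusion and satisfies $A\subseteq\cl(A)=\cl(\cl(A))$. A poset is homotopy equivalent to its image under such a map \citep[Section 10]{Bj}. Hence $K$ is homotopy equivalent to $\Delta(\C\setminus\{\emptyset,X\})$. This complex has dimension $r-2$, and the sum of its top simplices is a nonzero reduced cycle by Thinness. So $\widetilde H_{r-2}(K)\ne0$. Viewing $2^X$ as the full simplex on $X$, we get $H_{r-1}(2^X,K)\ne0$.

Now let $w'$ be a nondegenerate refinement. We claim that each level set of $w'$ is a cube. Fix a value $s$ of $w'$, let $B$ be the unique basis with that value, and let $C=\{x:w'(B\cup\{x\})=s\}$. A set with value $s$ contains a basis with value $s$, so it contains $B$. By monotonicity, it is contained in $C$. Conversely, locality lets us add the elements of $C$ to $B$ one at a time without changing the value. So the level set is $[B,C]$.

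Since $w'$ refines $w$, every set in $K$ has a smaller $w'$-value than every set outside $K$. We can therefore pass from $K$ to $2^X$ by adding level sets of $w'$ in increasing order. By monotonicity, each intermediate family is a simplicial complex. By the long exact sequences of triples, some step has nonzero relative homology in degree $r-1$.

Suppose that this step adds $[B,C]$. Its relative chain complex is the augmented chain complex of the simplex on $C\setminus B$, shifted up by $|B|$. That complex has no homology unless $C=B$, and then its only homology is in degree $|B|-1$. Thus, $B$ is a basis of $w'$ with $|B|=r$. \qed

\end{document}
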